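\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\dist}{dist}

\title[Nonlinear obstacle problems in 2D]{On the fine structure of the free boundaries in nonlinear obstacle problems in 2D}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Sakai's structure theorem for the planar obstacle problem from the Laplacian to all real analytic uniformly elliptic operators. The operator may be fully nonlinear and non-convex, and the solution may change sign. Wherever the obstacle does not solve the equation, the coincidence set is semianalytic, so its components, cusps and double points cannot accumulate. The proof subtracts a solution with analytic free boundary and studies the difference in quasiconformal coordinates. We give applications to minimal surfaces over analytic obstacles and to the Pompeiu problem.
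\end{abstract}

\maketitle
\tableofcontents

\noindent{\footnotesize\textbf{AMS-Subject Classification.} 35R35, 35J60, 30C62.}

\section{Introduction}

Let $F(x,s,p,M)$ be a real analytic function of $x\in B_1\subset\R^2$, $s\in\R$, $p\in\R^2$ and a symmetric $2\times2$ matrix $M$. We assume that
\[
K^{-1}I\le F_M\le KI,
\]
where $K$ is locally bounded in $(x,s,p)$. We call $w\in C^{1,1}(B_1)$ a \emph{solution of the obstacle problem} for $F$ if
\begin{equation}\label{e:main}
F(x,w,\nabla w,D^2w)=0\quad\text{a.e. in }\Omega:=B_1\setminus\Lambda,\qquad \Lambda:=\{w=0,\ \nabla w=0\}.
\end{equation}
The main example is $w=u-\psi$, where $u$ is a membrane constrained to lie above an analytic obstacle $\psi$. In that case $\Lambda=\{u=\psi\}$, and $F(x,0,0,0)\ne0$ means that $\psi$ does not satisfy the equation at $x$. In general we put no sign condition on $w$. Our main result describes $\Lambda$ near every such point.

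\begin{theorem}[Structure of the coincidence set]\label{t:main}
Let $w$ solve \eqref{e:main} and let $x_0\in\partial\Lambda\cap B_1$ satisfy $F(x_0,0,0,0)\neq0$. After a rigid motion taking $x_0$ to $0$, one of the following holds near the origin.
\begin{enumerate}[\rm(a)]
\item \emph{Regular point:} $\Lambda=\{x_2\le f(x_1)\}$ with $f$ analytic.
\item \emph{Isolated point:} $\Lambda=\{0\}$.
\item \emph{Arc:} $\Lambda=\{x_2=f(x_1)\}$ with $f$ analytic.
\item \emph{Double point:} $\Lambda=\{f_-(x_1)\le x_2\le f_+(x_1)\}$, where $f_\pm$ are analytic, $f_\pm(0)=0$, and $f_-<f_+$ for $x_1\ne0$.
\item \emph{Cusp:} $\Lambda=\{x_1\ge0,\ f_-(x_1)\le x_2\le f_+(x_1)\}$, where $f_\pm$ are $C^1$, analytic for $x_1>0$, $f_\pm(0)=f_\pm'(0)=0$, and
\[
f_+(x_1)-f_-(x_1)=c\,x_1^{m+1/2}(1+o(1))
\]
for some $c>0$ and some integer $m\ge1$. The union of the two graphs is the image of an open interval under an injective real analytic map. If $w$ does not change sign, then $m$ is even.
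\end{enumerate}
In particular, $\Lambda$ is semianalytic near $x_0$, and points of type {\rm(b)}, {\rm(d)}, {\rm(e)} do not accumulate at $x_0$.
\end{theorem}

For $\Delta w=f(x)$ with $f$ analytic, this is the theorem of Sakai \cite{S1,S2}. His proof uses the Schwarz function, which is not available for nonlinear operators, or even for $\Delta+k^2$. For minimal surfaces, Kinderlehrer \cite{K}, following Lewy and Stampacchia \cite{LS}, showed that the free boundary is an analytic curve when the domain is strictly convex and the obstacle is analytic and concave. The case of a vertical cylindrical obstacle arises in the recent work \cite{DDF}.

Without such geometric assumptions, one knows the behavior at regular points \cite{C,KN} and the shape of single components of the interior of $\Lambda$ \cite{CR,M}. One can also cover the singular set by manifolds; see \cite{FS,FRS,FZ} for the Laplacian and \cite{SY} for convex fully nonlinear operators. These methods do not control the number of components or of singular points, and for $C^\infty$ data both can be infinite \cite{Sch}. To our knowledge, the finiteness in Theorem~\ref{t:main} is new already in the following two cases.

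\begin{theorem}[Minimal surfaces over analytic obstacles]\label{t:minimal}
Let $\psi$ be analytic in an open set $U\subset\R^2$, and let the Lipschitz function $u\ge\psi$ minimize the area of its graph among compactly supported perturbations lying above $\psi$. Suppose that the mean curvature of the graph of $\psi$ does not vanish on $\partial\{u=\psi\}\cap U$. Then Theorem~\ref{t:main} describes $\{u=\psi\}$ at every free boundary point. If this set is compact, it has finitely many components and its boundary is a finite union of points and analytic arcs.
\end{theorem}

A compact set $E\subset\R^2$ of positive measure \emph{fails the Pompeiu property} if some non-zero continuous function has integral zero over every congruent copy of $E$. Analyticity of $\partial E$ is known for Lipschitz boundaries \cite{W2} and under a thickness condition on the complement \cite{CKS}. In the plane no such hypothesis is needed to determine the structure of $E$.

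\begin{theorem}[Sets failing the Pompeiu property]\label{t:pompeiu}
Suppose that $E$ fails the Pompeiu property and that $\R^2\setminus E$ is connected. Then $E$ agrees, up to a null set, with a bounded open semianalytic set whose boundary points are all of the types {\rm(a)--(e)}.
\end{theorem}

The proof of Theorem~\ref{t:main} rests on two further results. Replacing $w$ by $-w$ and changing $F$ accordingly, we assume from now on that $F(x,0,0,0)<0$ near the point under study. For a unit vector $e$, let $c(e)>0$ be defined by $F(x_0,0,0,c(e)\,e\otimes e)=0$.

\begin{theorem}[Blow-ups]\label{t:blowup}
For $x_0$ as in Theorem~\ref{t:main} there is $\alpha>0$ such that
\[
\nabla w(x_0+x)=\nabla w_0(x)+O(|x|^{1+\alpha}),
\]
where $w_0$ is a non-degenerate quadratic form, or $\frac12c(e)(x\cdot e)_+^2$, or $\frac12c(e)(x\cdot e)^2$.
\end{theorem}

The last case is the difficult one. There, after an affine change of variables and multiplication of $w$ and $F$ by positive constants, we have $x_0=0$ and
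\begin{equation}\label{e:norm}
w_0=\tfrac12x_2^2,\qquad F(0,0,0,e_2\otimes e_2)=0,\qquad F_M(0,0,0,e_2\otimes e_2)=I.
\end{equation}
Let $\phi$ be analytic with $\phi(0)=\phi'(0)=0$. The Cauchy--Kovalevskaya theorem gives a unique analytic solution $W=W_\phi$ of $F=0$ near $0$ such that $W=|\nabla W|=0$ on $\{x_2=\phi(x_1)\}$. We call $W$ a \emph{comparison solution} and set
\[
\nu(W):=\sup\big\{\mu:\ |\nabla(w-W)|=O(|x|^\mu)\big\}\in(1,\infty].
\]

\begin{theorem}[Unique continuation]\label{t:uc}
Assume \eqref{e:norm}. If $\sup_W\nu(W)=\infty$, then $w$ is itself a comparison solution near the origin.
\end{theorem}

Our starting point is an idea of Ferreri, Spolaor and Velichkov \cite{FSV1}; see also \cite{DSV,FSV2}. To study a Bernoulli free boundary touching an analytic curve, they extend the curve to a second solution. The difference of the two sheets solves a linear problem with rough coefficients, which a quasiconformal map turns into the harmonic thin obstacle problem. In our setting no analytic curve is given, and it has to be constructed. We proceed as follows:
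\begin{itemize}
\item for each comparison solution $W$ we choose a quasiconformal chart in which its free boundary is straight and the linearized operator has principal part $\Delta$; there $w-W$ solves a perturbed thin obstacle problem with a measurable Beltrami coefficient;
\item in this chart, a bound on the first $k$ Taylor coefficients of the unknown curve gives a bound on almost $2k$ of them, with a loss polynomial in $k$ and no loss of radius; iteration proves Theorem~\ref{t:uc};
\item if instead $\nu(W)$ has a finite maximum, a best comparison solution leaves a homogeneous remainder, from which we read the shape of $\Lambda$.
\end{itemize}

\begin{remark}
Several other ideas are borrowed. Approximation to increasing order by solutions with a thin coincidence set comes from \cite{FRS,FZ}, and the good sign in \eqref{e:jacL} is a counterpart of the frequency formula of \cite{FS}. Complex characteristic coordinates, reflection through the Riemann function, and squaring the gradient of a thin obstacle solution are due to Lewy \cite{L1,L2,L3}; see also \cite{V}. The map $Q$ in Section~\ref{s:blowup} is modelled on the radial projection used for pseudoholomorphic cycles in \cite{RT}. We make no claim at points where $F(x,0,0,0)=0$.
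\end{remark}

\section{Proof of Theorem \ref{t:blowup}}\label{s:blowup}

We work in a small neighborhood of the given point. Constants depend on $F$ and on $\|w\|_{C^{1,1}}$. The difference quotients of $w$ solve uniformly elliptic equations with bounded right-hand side in $\Omega$. The planar $C^{1,\gamma}$ estimate \cite[Chapter 12]{GT} therefore gives
\begin{equation}\label{e:int}
[D^2w]_{C^{\gamma}(B_{r/2}(x))}\le Cr^{-\gamma}\qquad\text{if }B_r(x)\subset\Omega,
\end{equation}
and $w$ is smooth in $\Omega$. We also have, for small $r$,
\begin{equation}\label{e:nondeg}
\sup_{B_r(y)}|\nabla w|\ge cr\qquad\text{if }y\in\overline\Omega.
\end{equation}
Indeed, let $y\in\Omega$ and suppose that $w-c|x-y|^2$ has an interior maximum. It is not in $\Lambda$, since there the gradient is non-zero. It is not in $\Omega$ either, since $F(x,w,\nabla w,2cI)<0$ for small $c$. So the maximum over $\overline B_r(y)$ is attained on the boundary, which gives \eqref{e:nondeg}.

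\subsection{An almost monotone area}
Let $x_0=0\in\partial\Lambda$, $F_0(M):=F(0,0,0,M)$ and $\mathcal S:=\{F_0=0\}$. By ellipticity,
\[
\sigma(M):=M_{11}-M_{22}-2iM_{12}
\]
is a bi-Lipschitz analytic map of $\mathcal S$ onto $\C$. It sends the singular matrices of $\mathcal S$ to the star-shaped analytic Jordan curve $\mathcal C=\{c(e)\bar e^{\,2}:|e|=1\}$. Let $S>0$ be the area enclosed by $\mathcal C$.

For $x\ne0$, the symmetric matrices with $Mx=\nabla w(x)$ form a line of direction $x^\perp\otimes x^\perp$. This line meets $\mathcal S$ in exactly one point $Q(x)$, which depends smoothly on $x/|x|$ and $\nabla w(x)/|x|$. Thus $q:=\sigma(Q)$ is bounded, $|Dq|\le C/|x|$, and $q(\Lambda\setminus\{0\})\subset\mathcal C$. Differentiating $Qx=\nabla w$ gives
\begin{equation}\label{e:dQ}
(\partial_kQ)\,x=Ne_k,\qquad N:=D^2w-Q.
\end{equation}

A matrix $H$ tangent to $\mathcal S$ satisfies $a:H=0$ for a uniformly elliptic $a$, so $|Hx|$ is comparable to $|\sigma(H)||x|$. The isomorphism $\sigma(H)\mapsto Hx$ reverses orientation: for $a=I$ it is $\sigma\mapsto\bar\sigma\bar x/2$, and the general case follows by continuity in $a$. Hence $|x||Dq|$ is comparable to $|N|$, and $|x|^2\Jac q$ equals $-\det N$ times a factor between two positive constants.

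In $\Omega$ we have $F_0(D^2w)-F_0(Q)=O(|x|)$, so $-\det N\ge c|N|^2-C|x|^2$. Almost everywhere in $\Lambda$ we have $Nx=0$. Therefore
\begin{equation}\label{e:jacq}
\Jac q\ge c|Dq|^2\chi_\Omega-C,\qquad \Big|\partial_r\frac{\nabla w}{r}\Big|=\frac{|Nx|}{r^2}\le C|Dq|\chi_\Omega .
\end{equation}
Define
\[
\mathcal A(r):=\oint_{\partial B_r}\re q\;d(\im q),\qquad \mathcal E(r):=\int_{\Omega\cap B_r}|Dq|^2 .
\]
The function $\mathcal A$ is bounded. By Stokes' theorem, $\mathcal A(r)+Cr^2$ is non-decreasing and
\begin{equation}\label{e:EA}
c\,\mathcal E(r)\le\mathcal A(r)-\mathcal A(0^+)+Cr^2 .
\end{equation}
We claim that for a.e. $r$
\begin{equation}\label{e:iso}
\dist(\mathcal A(r),S\Z)\le C\Big(\int_{\Omega\cap\partial B_r}|Dq|\Big)^2\le Cr\mathcal E'(r).
\end{equation}
If $\partial B_r\subset\Omega$, this is the isoperimetric inequality. Otherwise, each arc of $\Omega\cap\partial B_r$ is mapped to a curve of some length $\ell_i$ with endpoints on $\mathcal C$. Replace it by the shorter arc of $\mathcal C$ with the same endpoints. This changes $\mathcal A(r)$ by at most $C\sum\ell_i^2$ and produces a closed curve in $\mathcal C$, which proves \eqref{e:iso}.

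Since $\mathcal E$ is finite, $\liminf_{r\to0}r\mathcal E'(r)=0$, and so $\mathcal A(0^+)\in S\Z$. Let $r_0$ be small and such that $\mathcal A(r_0)-\mathcal A(0^+)\le S/4$. For $r\le r_0$, the distance in \eqref{e:iso} equals $|\mathcal A(r)-\mathcal A(0^+)|$. Thus $\mathcal E\le Cr\mathcal E'+Cr^2$, which gives
\[
\mathcal E(r)\le C(\mathcal E(r_0)+r_0^2)(r/r_0)^{4\alpha}
\]
for a uniform $\alpha>0$. By \eqref{e:jacq} and a dyadic sum, $\nabla w(r\,\cdot)/r$ converges in $L^1(\partial B_1)$ at the square root of this rate. These functions are uniformly Lipschitz. Interpolating, we find a $2$-homogeneous $w_0$ such that
\begin{equation}\label{e:rate}
|\nabla w(x)-\nabla w_0(x)|\le C(\mathcal E(r_0)+r_0^2)^{1/4}\,|x|\,(|x|/r_0)^{\alpha}\qquad\text{in }B_{r_0}.
\end{equation}

By \eqref{e:nondeg}, $w_0\neq0$. In $\{\nabla w_0\ne0\}$ we have $F_0(D^2w_0)=0$ by \eqref{e:int}, and $D^2w_0\,x=\nabla w_0$ by homogeneity. So $N=0$ for $w_0$, and \eqref{e:dQ} shows that $D^2w_0$ is constant on each component of this set. If the constant matrix is invertible, the component is $\R^2\setminus\{0\}$. Otherwise the matrix is $c(e)e\otimes e$ and the component is a half-plane bounded by $e^\perp$. This proves Theorem~\ref{t:blowup}.\qed

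\subsection{Regular points}
If $w_0$ is a quadratic form, its map $q$ is constant and $\mathcal A(0^+)=0$. If $w_0=\frac12c(e)(x\cdot e)_+^2$, its map $q$ runs once clockwise around $\mathcal C$ and $\mathcal A(0^+)=-S$. This gap gives the following lemma.

\begin{lemma}\label{l:flat}
For every small $\delta>0$ there is $\eps>0$ with the following property. Let $r\le\eps$, let $w$ be a solution in $B_r(y)$ with $y\in\Lambda$, and suppose that
\[
|\nabla w(x)-c(e)((x-y)\cdot e)_+\,e|\le\eps r\qquad\text{in }B_r(y).
\]
Then, in $B_{r/4}(y)$, the set $\Lambda$ is the closed subgraph, in the direction $e$, of an analytic function with slope at most $\delta$. In $\Omega\cap B_{r/4}(y)$ we have $|D^2w-c(e)e\otimes e|\le\delta$, and $D^2w$ is continuous up to the graph.
\end{lemma}

\begin{proof}
Here $o(1)$ refers to $\eps\to0$. By the hypothesis and \eqref{e:nondeg}, each $x_0\in\partial\Lambda\cap B_{r/2}(y)$ is within $C\eps r$ of $y+e^\perp$. The integral defining $\mathcal A$ is continuous under uniform convergence of uniformly Lipschitz curves. So, with center $x_0$, we have $\mathcal A(r/2)=-S+o(1)$. By \eqref{e:EA}, the blow-up at $x_0$ is a half-plane solution and $\mathcal E(r/2)=o(1)$.

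Thus \eqref{e:rate} holds at all these points with $r_0=r/2$ and constant $o(1)$. Comparing two such expansions shows that the direction $e_{x_0}$ is H\"older continuous in $x_0$ and close to $e$. By \eqref{e:rate} and \eqref{e:nondeg}, a cone at $x_0$ around $e_{x_0}$ lies in $\Omega$ and the opposite cone lies in $\Lambda$. Their openings are close to $\pi$ and tend to $\pi$ at small scales. Hence $\partial\Lambda$ is a $C^1$ graph with small slope.

For $x\in\Omega$, let $x_0$ be a nearest point of $\Lambda$. Interpolating between \eqref{e:int} and \eqref{e:rate}, we see that $D^2w(x)$ differs from the Hessian of the blow-up at $x_0$ by $o(1)(|x-x_0|/r)^{\alpha'}$, for some $\alpha'>0$. This gives the claims on $D^2w$.

Finally we use \cite[Theorem 1]{KN}: if a solution of an analytic elliptic equation with $F(x,0,0,0)\ne0$ is $C^2$ up to a $C^1$ boundary on which it has zero Cauchy data, then this boundary is analytic.
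\end{proof}

\section{Proof of Theorem \ref{t:uc}}\label{s:uc}

We assume \eqref{e:norm}. The rescaling $w(rx)/r^2$ solves the problem for $F_r(x,s,p,M):=F(rx,r^2s,rp,M)$. All constants below are uniform in $r\le1$.

\subsection{Quasiconformal reduction of the difference}
Write $z=\xi+i\eta$. For $\phi$ holomorphic in $B_\rho\subset\C$, set $\|\phi\|_\rho:=\max_{j\le8}\sup_{B_\rho}|\phi^{(j)}|$. Let $W=W_\phi$ with $\|\phi\|_\rho\le1$ and $\rho\le\rho_0$. Proposition~\ref{p:ext} gives a chart $T=T_\phi$, defined on the whole of $B_\rho$, which sends the real axis to the graph of $\phi$ and is isothermal for the linearization of $F$ at $W$. We keep the names $\Lambda$ and $\Omega$ for their preimages under $T$.

We have $W\circ T=\frac12\eta^2h$, with $h$ analytic and $|h-1|\le C\rho_0$. Define
\[
v:=\frac{(w-W)\circ T}{h},\qquad g:=v_\eta+iv_\xi=2iv_z .
\]
The function $g$ is uniformly Lipschitz, and
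\begin{equation}\label{e:onL}
g=-\eta\quad\text{on }\Lambda .
\end{equation}
In $\Omega$, both $v$ and the zero function solve the transformed equation. After division by a positive factor, its linearization at zero is a real operator
\[
Lv=v_{z\bar z}+bv_z+\bar bv_{\bar z}+b_0v .
\]
By Proposition~\ref{p:ext}, the coefficients extend holomorphically to $(z,\zeta)\in B_\rho\times B_\rho$, where $\zeta$ replaces $\bar z$. They are bounded there together with their first derivatives. For a uniform $\kappa<1$, we have in $\Omega$
\begin{align}
|Lv|&\le C\big(|Dg|^2+|g|^2+v^2\big),\label{e:quad}\\
|g_{\bar z}|&\le\min\{\kappa,C|g_z|\}\,|g_z|+C(|g|+|v|).\label{e:belt}
\end{align}
The first inequality is Taylor's formula. For the second, subtracting the two equations gives $A:D^2v=O(|g|+|v|)$, where $A$ is measurable, uniformly elliptic, and $|A-I|\le C|D^2v|$. In complex notation this implies $|g_{\bar z}|\le\frac{|\sigma(A)|}{\operatorname{tr}A}|g_z|+C(|g|+|v|)$, and \eqref{e:belt} follows. These constants do not increase when $\rho_0$ decreases.

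\begin{lemma}\label{l:local}
There is $\beta>0$ such that the following holds. Let $B_{2r}(z_0)\subset B_\rho$, $m:=\sup_{B_{2r}(z_0)}(|g|+|v|)$ and $s\le r$. Then
\begin{equation}\label{e:morrey}
\int_{\Omega\cap B_s(z_0)}|Dg|^2\le Cm^2(s/r)^{2\beta}.
\end{equation}
If $g_s^\pm$ are the averages of $g$ over the upper and lower halves of $B_s(z_0)$, and $\omega:=Cm(s/r)^\beta$, then
\begin{equation}\label{e:cone}
\re g_s^+-\omega\le\re g(z_0)\le\re g_s^-+\omega,\qquad|\im g(z_0)-\im g_s^\pm|\le\omega .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{e:onL} and \eqref{e:belt}, $\Jac g\ge c|Dg|^2\chi_\Omega-Cm^2$. For a cutoff $\vartheta$,
\[
\int\vartheta^2\Jac g=\int\im g\;d(\vartheta^2)\wedge d(\re g),
\]
and the last integrand vanishes on $\Lambda$. By Cauchy--Schwarz, this gives \eqref{e:morrey} for $s=r$.

Next let $\ell:=\int_{\Omega\cap\partial B_s(z_0)}|Dg|$. We have $|\oint_{\partial B_s(z_0)}\im g\,d(\re g)|\le\ell^2$. Indeed, if the circle meets $\Lambda$, then $|\im g|\le\ell$ on it and $\Lambda$ does not contribute; otherwise we subtract a constant from $\im g$. So the left side $\mathcal E(s)$ of \eqref{e:morrey} satisfies $\mathcal E\le Cs\mathcal E'+Cm^2s^2$, which proves \eqref{e:morrey}.

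Almost everywhere on $\Lambda$ we have $\nabla\im g=0$ and $\nabla\re g=-e_2$. Integrate along rays from $z_0$. On upward rays $\Lambda$ can only decrease $\re g$, and on downward rays it can only increase it. After averaging, the contribution of $\Omega$ is at most $C\int_{\Omega\cap B_s(z_0)}|Dg|/|z-z_0|$, which is bounded by $\omega$ thanks to \eqref{e:morrey}.
\end{proof}

We also need to compare two comparison solutions.

\begin{lemma}\label{l:two}
Let $\widehat W=W_{\hat\phi}$. Suppose that, in the chart of $W$, the graph of $\hat\phi$ is $\eta=s(\xi)=s_n\xi^n+O(\xi^{n+1})$, with $n\ge2$. Then $\hat v:=(\widehat W-W)\circ T/h$ satisfies
\begin{gather}
\hat v_\eta+i\hat v_\xi=-s_nz^n+O(|z|^{n+1}),\qquad L\hat v=O(|z|^{2n-2}),\label{e:two1}\\
\hat v(\xi,0)=O(\xi^{2n}),\qquad\hat v_\eta(\xi,0)=-s(\xi)+O(\xi^{2n-1}).\label{e:two2}
\end{gather}
Moreover $\hat\phi-\phi=\tau s+O(\xi^{2n-1})$, where $\tau$ depends only on $\phi$, is holomorphic and uniformly bounded in $B_\rho$, and $\tau(0)=1$.
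\end{lemma}

\begin{proof}
The function $\hat v$ is analytic, is $O(|z|^3)$, and satisfies \eqref{e:quad} near $0$. Its lowest homogeneous part is therefore harmonic. On the curve we have $\hat v=-s^2/2$ and $\hat v_\eta=-s$. A harmonic polynomial is determined by its Cauchy data on the axis. So the parts of degree at most $n$ vanish, and the next one is $-s_n\im z^{n+1}/(n+1)$. This gives \eqref{e:two1}. Moving from the curve to the axis gives \eqref{e:two2}.

Finally, $\Psi:=T_2-\phi(T_1)$ vanishes on the axis and equals $(\hat\phi-\phi)(T_1)$ on the curve. Take $\tau:=\Psi_\eta(\cdot,0)$.
\end{proof}

\subsection{A weighted estimate}
We now fix $\rho_0$ so small that the absorption in the next proof is possible, and we take $\rho\in[\rho_0/2,\rho_0]$. Constants may depend on $\rho_0$, but never on $k$.

\begin{lemma}\label{l:weight}
Let $k\ge8$. Suppose that $g=O(|z|^{k+1/2})$ as $z\to0$ and that $|g|\le k^{-2}|z|^2$ in $B_\rho$. Then
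\begin{equation}\label{e:weight}
\int_{\Omega\cap B_\rho}\Big(\frac\rho{|z|}\Big)^{2k-2}|Dg|^2\le Ck^3,\qquad |g|+|v|\le Ck^2\Big(\frac{|z|}\rho\Big)^{k-1}\quad\text{in }B_\rho .
\end{equation}
\end{lemma}

\begin{proof}
Let $G:=z^{-k}g$. Almost everywhere on $\Lambda$ we have $G_z=z^{-k}(\frac i2+\frac{k\eta}z)$ and $G_{\bar z}=-\frac i2z^{-k}$. Hence
\begin{equation}\label{e:jacL}
\Jac G=k(k-1)\frac{|G|^2}{|z|^2}\ge|\partial_rG|^2\qquad\text{a.e. on }\Lambda .
\end{equation}
In $\Omega$ we use $z^{-k}g_z=G_z+kG/z$. Fix $\theta>0$ with $\kappa':=\kappa(1+\theta)<1$. Where $k|G|/|z|\le\theta|G_z|$, we have $\kappa|z^{-k}g_z|\le\kappa'|G_z|$. Elsewhere $|g_z|\le Ck|g|/|z|$, and so
\[
|z|^{-k}|g_z|^2\le Ck^2|g||G|/|z|^2\le C|G|.
\]
In both cases \eqref{e:belt} gives $|G_{\bar z}|\le\kappa'|G_z|+C|G|+C|z|^{-k}|v|$. Together with \eqref{e:jacL}, this yields
\[
\Jac G\ge c\big(|\partial_rG|^2+|DG|^2\chi_\Omega\big)-C\big(|G|^2+|z|^{-2k}v^2\big).
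\]

We integrate over $B_\rho\setminus B_\delta$. By \eqref{e:morrey} and the decay of $g$, the function $|DG|\chi_\Omega$ is in $L^2$. Also $\Lambda\cap\partial B_\delta$ has length $O(\delta^{k+1/2})$, by \eqref{e:onL}. So the length of the curve $G(\partial B_\delta)$ tends to zero along a sequence $\delta\to0$, and the inner boundary term disappears. The outer one is at most $Ck\rho^{-2k}$.

From $v(z)=\int_0^1z\cdot\nabla v(sz)\,ds$ we get $\||z|^{-k}v\|_{L^2}\le\|G\|_{L^2}$. Integration along rays gives, with an absolute constant,
\[
\int_{B_\rho}|G|^2\le C\rho^2\int_{B_\rho}|\partial_rG|^2+C\rho\int_{\partial B_\rho}|G|^2 .
\]
For $\rho_0$ small, independently of $k$, the lower order terms are absorbed, and
\[
\int_{B_\rho}|G|^2+\int_{\Omega\cap B_\rho}|DG|^2\le Ck\rho^{-2k}.
\]
This implies the first bound in \eqref{e:weight}.

For the second, let $\mathfrak m:=\sup_{B_\rho}|g|(\rho/|z|)^{k-1}<\infty$. Then $|v|\le\mathfrak m(|z|/\rho)^{k-1}$ as well. If $|z_0|\ge\rho(1-3/k)$, the weight at $z_0$ is bounded. Otherwise we apply \eqref{e:cone} with $r=|z_0|/k$ and $s=\eps r$. The weight varies by a bounded factor on $B_{2r}(z_0)$, so
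\[
|g(z_0)|(\rho/|z_0|)^{k-1}\le C\eps^{-1}k^{3/2}+C\eps^\beta\mathfrak m .
\]
For a small fixed $\eps$ we obtain $\mathfrak m\le Ck^2$.
\end{proof}

\subsection{Doubling the number of controlled coefficients}
Suppose that $\sup_W\nu(W)=\infty$. By Lemma~\ref{l:two}, applied after a rescaling, the vanishing order of $\nabla(W_{\hat\phi}-W_\phi)$ equals that of $\hat\phi-\phi$. Hence there is a real formal series $\sum_{j\ge2}c_j\xi^j$ whose truncations satisfy
\[
\nu(W_k)\ge k+1,\qquad\text{where }\ \phi_k:=\sum_{j\le k}c_j\xi^j,\quad W_k:=W_{\phi_k}.
\]

\begin{lemma}\label{l:double}
Let $k\ge8$ and $\|\phi_k\|_\rho\le1$. Suppose that the function $g$ associated with $W_k$ satisfies $|g|\le k^{-2}|z|^2$ in $B_\rho$. Then
\[
|c_j|\le Ck^7\rho^{-j}\qquad\text{for }k<j\le2k-4 .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: an almost holomorphic function.} Let $b^*$ be the holomorphic extension of $\bar b$. The Riemann function $R(z,\zeta;t)$ is the solution in $B_\rho^3$ of
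\[
R(z,\zeta;t)-\int_t^z(b^*R)(z',\zeta)\,dz'-\int_t^\zeta(bR)(z,\zeta')\,d\zeta'+\int_t^z\!\!\int_t^\zeta b_0R\,d\zeta'dz'=1 .
\]
Successive approximation shows that $R$ is holomorphic and uniformly bounded together with its first derivatives. By uniqueness, $R(z,\bar z;t)$ is real when $t$ is real. Moreover $R(t,t;t)=1$, $R_\zeta=bR$ when $z=t$, and
\[
R_{z\zeta}-(bR)_z-(b^*R)_\zeta+b_0R=0 .
\]
On the real plane $\zeta=\bar z$, set $\Theta_1:=R(v_z+\bar bv)$ and $\Theta_2:=v(R_\zeta-bR)$. Then
\[
\partial_{\bar z}\Theta_1-\partial_z\Theta_2=R\,Lv,\qquad\Theta_2(t;t)=0 .
\]
Define the bounded, locally Lipschitz function
\[
\Phi(t):=\int_0^1\big(t\,\Theta_1(st;t)+\bar t\,\Theta_2(st;t)\big)\,ds,\qquad t\in B_\rho .
\]
The $\bar t$-derivative of the integrand is $st\,(R\,Lv)(st;t)+\frac d{ds}\big(s\Theta_2(st;t)\big)$. Therefore, for smooth $v$ and then by approximation for $v\in C^{1,1}$,
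\begin{equation}\label{e:dbar}
\Phi_{\bar t}(t)=t\int_0^1s\,R(st,s\bar t;t)\,Lv(st)\,ds\qquad\text{a.e.}
\end{equation}

\emph{Step 2: expansion at the origin.} Apply Lemma~\ref{l:two} to $\widehat W=W_{3k}$ with $n=k+1$, and let $\eta=\hat s(\xi)$ be the corresponding curve. Define $\widehat\Phi$ near $0$ as above, with $\hat v$ in place of $v$. Then $\Phi-\widehat\Phi=O(|t|^{2k})$. The function $\widehat\Phi$ is real analytic, and $\widehat\Phi_{\bar t}=O(|t|^{2k})$ by \eqref{e:two1} and \eqref{e:dbar}. Thus
\[
\Phi(t)=\sum_{1\le j<2k}\Pi_jt^j+O(|t|^{2k})
\]
for some $\Pi_j\in\C$. For real $t$, \eqref{e:two2} gives
\begin{equation}\label{e:volt}
\sum_{j<2k}\Pi_jt^j=\frac i2\int_0^tR(\xi,\xi;t)\,\hat s(\xi)\,d\xi+O(t^{2k}).
\end{equation}
In particular, the $\Pi_j$ are purely imaginary.

\emph{Step 3: the Cauchy formula.} Let $1\le j\le2k-3$. Since $R(z,\bar z;t)$ is real for real $t$,
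\[
\big|\im\big(t^{-j}R(st,s\bar t;t)\big)\big|\le Cj\,|t|^{-j}\,\frac{|\im t|}{|t|}.
\]
Apply the Cauchy--Pompeiu formula to $t^{-j-1}\Phi$ on annuli and take imaginary parts. Using \eqref{e:dbar}, the fact that $Lv$ is real, and the substitution $z=st$, we get
\[
|\Pi_j|\le C\rho^{-j}+Cj\int_{B_\rho}|z|^{-j}\frac{|\eta|}{|z|}|Lv| .
\]
By \eqref{e:quad} and \eqref{e:weight}, the integral over $\Omega$ is at most $Ck^4\rho^{-j}$. On $\Lambda\cap\partial B_r$ we have $|Lv|\le C$ and $|\eta|=|g|\le H(r):=Ck^2(r/\rho)^{k-1}$. In particular this set has length at most $CH(r)$. So the integral over $\Lambda$ is at most
\[
C\int_0^\rho r^{-j-1}H(r)^2\,dr\le Ck^4\rho^{-j}.
\]
Hence $|\Pi_j|\le Ck^5\rho^{-j}$.

\emph{Step 4: back to the curve.} Let $\tilde s$ be the holomorphic solution in $B_\rho$ of the Volterra equation
\[
\tilde s(t)+\int_0^t\partial_tR(\xi,\xi;t)\,\tilde s(\xi)\,d\xi=-2i\sum_{j\le2k-3}j\,\Pi_jt^{j-1}.
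\]
Gronwall's lemma on rays gives $|\tilde s|\le Ck^7$. Differentiating \eqref{e:volt}, we see that $\hat s$ solves the same equation up to $O(t^{2k-3})$. Thus $\hat s-\tilde s=O(t^{2k-3})$, and Lemma~\ref{l:two} gives
\[
\phi_{3k}-\phi_k=\tau\tilde s+O(\xi^{2k-3}).
\]
The Cauchy estimates for $\tau\tilde s$ in $B_\rho$ conclude the proof.
\end{proof}

\subsection{The iteration}
Let $k_0$ be large, depending only on the constants above. Set
\[
k_{n+1}:=\lfloor3k_n/2\rfloor,\qquad\rho_{n+1}:=\rho_n(1-k_n^{-1/2}).
\]
Then $\rho_n\ge\rho_0/2$ for all $n$. We claim that, after one rescaling of $w$, for every $(k,\rho)=(k_n,\rho_n)$ we have
\begin{equation}\label{e:ind}
\|\phi_k\|_\rho\le1-\frac1k,\qquad|\nabla(w-W_k)(x)|\le k^{-3}|x|^2\quad\text{in }T_{\phi_k}(B_\rho).
\end{equation}
Rescaling replaces $c_j$ by $c_jr^{j-1}$, and $\nu(W_{k_0})>2$. So \eqref{e:ind} holds for $n=0$ if $r$ is small.

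Assume \eqref{e:ind} for $(k,\rho)$. Let $(k',\rho')$ be the next pair and $\rho'':=(\rho+\rho')/2$. Write $\delta_k$ for any quantity of the form $Ck^Ce^{-\sqrt k/2}$. Integrating \eqref{e:ind} along the images of rays gives $|w-W_k|\le Ck^{-3}|x|^3$. Hence $|g|\le Ck^{-3}|z|^2\le k^{-2}|z|^2$. Lemmas~\ref{l:weight} and~\ref{l:double} apply, and give
\[
\|\phi_{k'}-\phi_k\|_{\rho''}\le\delta_k,\qquad|\nabla(w-W_k)|\le\delta_k|x|^2\quad\text{in }T_{\phi_k}(B_{\rho''}).
\]
In particular $\|\phi_{k'}\|_{\rho''}\le1-1/k'$.

By Proposition~\ref{p:ext}, the two charts differ by at most $\delta_k$ in $C^1(B_{\rho''})$, and so do the two Hessians read in these charts. Since $\delta_k\ll\rho''-\rho'$, we have $T_{\phi_{k'}}(B_{\rho'})\subset T_{\phi_k}(B_{\rho''})$. The chain rule and the bounds on higher derivatives give $|D^3(W_{k'}-W_k)|\le\delta_k$ on the smaller set. The two solutions have the same $2$-jet at $0$, so on this set
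\[
|\nabla(w-W_{k'})|\le\delta_k|x|^2\le(k')^{-3}|x|^2 .
\]
This proves \eqref{e:ind} for all $n$.

The polynomials $\phi_{k_n}$ converge in the norm $\|\cdot\|_{\rho_0/2}$ to some $\phi$. By Proposition~\ref{p:ext} and \eqref{e:ind}, $w=W_\phi$ near the origin.\qed

\section{Proof of Theorem \ref{t:main}}

If the blow-up is a non-degenerate quadratic form, then (b) holds. If it is a half-plane solution, Lemma~\ref{l:flat} gives (a). So we assume \eqref{e:norm}. If $\sup_W\nu(W)=\infty$, Theorem~\ref{t:uc} gives (c). From now on the supremum is finite.

Up to a rescaling, the notation of Section~\ref{s:uc} applies to any given comparison solution. We set $m(r):=\sup_{B_r}|g|$, so that $0<m(r)\le Cr^{1+\alpha}$.

\subsection{Reduction to the harmonic thin obstacle problem}

\begin{lemma}\label{l:limit}
Let $r_n\to0$ and $m_n>0$ with $\eps_n:=m_n/r_n\to0$. Suppose that $g_n(z):=g(r_nz)/m_n$ satisfies $|g_n|\le H$ in $B_R$. Then $\Lambda_n:=\Lambda/r_n$ is contained in $\{|\eta|\le H\eps_n\}$ in $B_R$. There is a function $g_0$, holomorphic off the real axis and with continuous traces $g_\pm$ from above and below, such that, along a subsequence and locally in $B_R$:
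\begin{enumerate}[\rm(i)]
\item $g_n-g_0\to0$ uniformly on $\{|\eta|>H\eps_n\}$, and $\im g_n\to\im g_0$ uniformly;
\item if $z_n\to\xi\in\R$, the limit points of $\re g_n(z_n)$ lie in $[\re g_+(\xi),\re g_-(\xi)]$; in particular $\sup_{B_r}|g_n|\to\sup_{B_r}|g_0|$ for $r<R$;
\item with $g_0^*(z):=\overline{g_0(\bar z)}$, the functions $P:=g_0+g_0^*$ and $Z:=(g_0-g_0^*)^2$ are holomorphic in $B_R$ and real on the axis.
\end{enumerate}
\end{lemma}

\begin{proof}
The inclusion follows from \eqref{e:onL}. By \eqref{e:morrey} and Morrey's lemma, the $g_n$ are uniformly H\"older on each side of the strip. The $\im g_n$ are uniformly H\"older across it, since their gradients vanish a.e. on $\Lambda_n$. This gives (i), and (ii) follows from \eqref{e:cone}.

By \eqref{e:belt} and \eqref{e:morrey}, the local $L^1$ norm of $\partial_{\bar z}g_n$ outside $\Lambda_n$ is $O(\eps_n+r_n)$. So $g_0$ is holomorphic off the axis. It is also holomorphic near points of the axis where $\im g_0\ne0$, because $\Lambda_n$ stays away from them. Thus $\im g_+=\im g_-$, and at each point either $g_+=g_-$ or both are real. It follows that $P$ and $Z$ are continuous across the axis and real on it. Morera's theorem gives (iii).
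\end{proof}

\begin{lemma}\label{l:order}
We have $\nu:=\nu(W)\in\frac12\Z$ and $m(r)=r^{\nu+o(1)}$. For $r_n=2^{-n}$ and $m_n=m(r_n)$, Lemma~\ref{l:limit} applies for every $R$, and each limit satisfies
\[
P=A_1z^\nu,\qquad Z=A_2z^{2\nu}.
\]
Here $A_1,A_2$ are real and not both zero, and $A_1=0$ if $\nu\notin\Z$.
\end{lemma}

\begin{proof}
Let $\nu_n:=\log_2(m_n/m_{n+1})$, and fix $\mu>0$ with $\mu\notin\frac12\Z$. We claim that, for large $n$, $\nu_n\le\mu$ implies $\nu_{n+1}\le\mu$.

Suppose not, and apply Lemma~\ref{l:limit} in $B_1$, dividing by $m_{n+1}$. The function $\mathcal N:=\max\{|g_0|,|g_0^*|\}$ is the larger modulus of the two values $(P\pm\sqrt Z)/2$, so $\log\mathcal N$ is subharmonic. It satisfies $\mathcal N\le2^\mu$ in $B_1$, $\max_{\partial B_{1/2}}\mathcal N=1$, and $\mathcal N\le2^{-\mu}$ in $B_{1/4}$. By the strong maximum principle, $\mathcal N=|2z|^\mu$ in the annulus $\{1/4<|z|<1\}$. A local branch of $(P\pm\sqrt Z)/2$ is then a non-zero multiple of $z^\mu$. Its continuation around the annulus has at most two values, so $2\mu\in\Z$. This contradiction proves the claim.

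Hence, for a dense set of $\mu$, the sequence $\nu_n$ eventually stays on one side of $\mu$. So it converges, and its limit is $\nu(W)$. Every limit $g_0$ therefore satisfies $\sup_{B_{2^j}}|g_0|=2^{j\nu}$ for all $j\in\Z$. Liouville's theorem, applied to $P$ and $Z$, gives the remaining assertions.
\end{proof}

\begin{lemma}\label{l:best}
There is a comparison solution for which every limit has $A_2\ne0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:order} we can choose $W$ with $\nu=\nu(W)$ maximal. There is nothing to prove unless $\nu$ is an integer, and then $\nu\ge2$. Set
\[
I(r):=\re\frac1{2\pi i}\oint_{\partial B_r}g\,z^{-\nu-1}dz .
\]
Along a convergent subsequence, $r_n^\nu I(r_n)/m_n\to A_1/2$.

On $\Lambda$ we have $g_{\bar z}=-i/2$, so $|\re(g_{\bar z}z^{-\nu-1})|\le C|\eta||z|^{-\nu-2}$. Using also \eqref{e:belt} and \eqref{e:morrey}, we find for $r'\in[r/2,r]$
\[
|I(r)-I(r')|\le Cr^{-\nu-1}\big(m(2r)^2+r^2m(2r)\big)\le r^{1+o(1)}.
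\]
Thus $I(r)=I_0+O(r^{1/2})$ for some $I_0\in\R$. If $I_0=0$, then every limit has $A_1=0$, and so $A_2\ne0$.

Suppose that some limit has $A_2=0$. By Lemma~\ref{l:limit}, $g_n\to A_1z^\nu/2$ locally uniformly along the corresponding subsequence, with $A_1\neq0$. Then $I_0\ne0$ and $g-I_0z^\nu=o(r_n^\nu)$ on $B_{4r_n}$. Let $\widehat W$ be the comparison solution with curve $\eta=-I_0\xi^\nu$. By Lemma~\ref{l:two} and maximality, $\nu(\widehat W)=\nu$. Moreover $\nabla(w-\widehat W)=o(r_n^\nu)$ on $B_{2r_n}$ along the subsequence. So the constant $I_0$ associated with $\widehat W$ is zero, and $\widehat W$ has the required property.
\end{proof}

\subsection{Structure of the coincidence set}
Fix $W$ as in Lemma~\ref{l:best}, a convergent subsequence $g_n$, and one of the two intervals $\mathcal I=\pm[1/4,4]$. On $\mathcal I$ we have
\[
A_2\xi^{2\nu}=(\re g_+-\re g_-)^2-4(\im g_0)^2 .
\]
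If this quantity is negative, then $\im g_0\ne0$, so $\Lambda_n$ avoids a neighborhood of $\mathcal I$ for large $n$.

If it is positive, then $a_\pm:=-g_\pm$ are real and $a_-<a_+$ on $\mathcal I$. Given $\xi_n\to\xi_0\in\mathcal I$, we rescale once more:
\[
p_n(z):=\eta+g_n(\xi_n+\eps_nz).
\]
These functions are uniformly Lipschitz and vanish on the rescaled coincidence set. Outside that set, $D(p_n-\eta)\to0$ in $L^2_{\rm loc}$, by \eqref{e:morrey}. So for any limit $p$, the function $p-\eta$ is locally constant on $\{p\ne0\}$. By Lemma~\ref{l:limit}(i), $p=\eta-a_\pm(\xi_0)$ when $\pm\eta$ is large. Following vertical lines, we find that $p$ vanishes at the heights $a_\pm(\xi_0)$. It also vanishes between them, since $p_\eta=1$ wherever $p\neq0$.

Up to an error $O(r_n)$, the function $p_n$ is the rescaled gradient of $w$. By \eqref{e:nondeg}, compact subsets of the strip $\{a_-(\xi_0)<\eta<a_+(\xi_0)\}$ lie in the rescaled coincidence set for large $n$. Hence $\Lambda_n$ contains a band of width comparable to $\eps_n$ around the curve
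\[
\eta=\eps_n\,\frac{a_+(\xi)+a_-(\xi)}2,\qquad\xi\in\mathcal I.
\]
Setting $w$ equal to zero on either side of this curve gives two local solutions. At scale $r_n$ they converge in $C^1$ to half-plane solutions. By Lemma~\ref{l:flat}, over $\pm[1/2,2]$ the set $\Lambda_n$ is the region between two analytic graphs. Their slopes tend to zero and their distance is comparable to $\eps_n$.

Every subsequence has a convergent subsequence, so on each side of the origin one of these two descriptions holds for all large $n$. Consecutive scales overlap, so it is always the same one. There are three cases.
\begin{itemize}
\item If $\nu\in\Z$ and $A_2<0$, we obtain (b).
\item If $\nu\in\Z$ and $A_2>0$, then $\Lambda$ lies between two $C^1$ graphs touching only at $0$. The part of $w$ above the upper graph, extended by zero, is a solution with a half-plane blow-up. The same holds for the lower part. Lemma~\ref{l:flat} gives (d).
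\item If $\nu=m+\frac12$, then $m\ge1$ and $A_2\xi^{2\nu}$ is positive on exactly one side, say $\xi>0$. We obtain the set in (e), with $f_+-f_-=x_1^{\nu+o(1)}$.
\end{itemize}
In the last case $g_0=-cz^\nu$, with $c>0$ and $0<\arg z<2\pi$. If $w$ does not change sign, then $v\ge0$ on the axis. Integrating $v_\xi=\im g$ along the negative axis gives $\sin\nu\pi>0$, so $m$ is even.

\subsection{Analyticity of the cusp}
We use the reflection principle of Ivashkovich and Sukhov \cite{IS}. Let $J$ be a real analytic almost complex structure and $\mathcal T$ a real analytic totally real submanifold. If a $J$-holomorphic map of the half-disc is continuous up to the diameter and sends it into $\mathcal T$, then it extends analytically across the diameter.

Consider points $(x,p,q,s)\in\R^2\times\R^2\times\C\times\C$ near $(0,0,-1,0)$. Let $M$ be the matrix determined by $\sigma(M)=q$ and $F(x,\re s,p,M)=0$. Let $a:=F_M$, and let $j$ be the rotation by a right angle for the metric $a^{-1}$. The map $H\mapsto H(j\cdot,\cdot)$ is a complex structure on the symmetric forms with $a:H=0$. We transport it by $\sigma$ to a complex structure $j'$ on $\C$.

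Differentiating the equation prescribes the traces $a^{il}w_{ilk}$ as analytic functions of $(x,p,q,s)$. So $D^3w=\mathsf T_0+\mathsf T$, where $\mathsf T_0$ is the symmetric tensor of least norm with these traces, and $\mathsf T$ is $a$-traceless. For such a tensor, $\mathsf T(j\cdot,\cdot,\cdot)=\mathsf T(\cdot,j\cdot,\cdot)$. Consequently
\[
d\sigma(D^2w)=\ell_0\,dx+\ell\,dx,
\]
where $\ell_0$ is an analytic function of $(x,p,q,s)$ and $\ell j=j'\ell$.

Define $J$ by requiring that the isomorphism
\[
(dx,\ dp-M\,dx,\ dq-\ell_0\,dx,\ ds-p\cdot dx)
\]
be complex linear for the structures $(j,j,j',i)$. Along the map $Y:=(x,\nabla w,\sigma(D^2w),w)$ these forms equal $(dx,0,\ell\,dx,0)$. So $Y$ is $J$-holomorphic on $(\Omega,j)$.

The four-dimensional manifold $\mathcal T:=\{p=0,\ \det M=0,\ \im s=0\}$ is totally real. To see this, suppose that a vector and its image under $J$ are both tangent to $\mathcal T$. Its first component $\dot x$ satisfies $jM\dot x=Mj\dot x$. As $M$ has rank one, both sides vanish, so $\dot x=0$. The last component is both real and imaginary, hence zero. The third then lies in a real line together with its image under $j'$, so it is zero too.

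By Lemma~\ref{l:flat} and \eqref{e:int}, applied at each scale, $D^2w\to e_2\otimes e_2$ at the vertex. Thus $Y$ is continuous on $\overline\Omega$ near $0$ and maps $\partial\Omega$ into $\mathcal T$. The intersection of $\Omega$ with a small square is a Jordan domain. By the measurable Riemann mapping theorem and Carath\'eodory's theorem, it has a $j$-conformal parametrization by a half-disc which extends homeomorphically to the boundary and sends $0$ to the vertex.

The reflection principle shows that this parametrization is analytic along the diameter near $0$. By Puiseux's theorem the cusp is semianalytic, and $f_+-f_-=x_1^{\nu+o(1)}$ improves to $c\,x_1^\nu(1+o(1))$. This proves (e) and concludes the proof of Theorem~\ref{t:main}.\qed

\section{Proof of Theorem \ref{t:minimal} and Theorem \ref{t:pompeiu}}

In Theorem~\ref{t:minimal}, $u$ is locally $C^{1,1}$ by \cite{BK}. The function $w=u-\psi\ge0$ solves \eqref{e:main} locally, with $\Lambda=\{u=\psi\}$ and
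\[
F(x,s,p,M)=\Big(I-\frac{(p+\nabla\psi)\otimes(p+\nabla\psi)}{1+|p+\nabla\psi|^2}\Big):(M+D^2\psi).
\]
Here $F(x,0,0,0)$ is a non-zero multiple of the mean curvature of the obstacle. So Theorem~\ref{t:main} applies, and the finiteness follows by compactness.\qed

\medskip
Let $E$ be as in Theorem~\ref{t:pompeiu}. By \cite{BST}, the Fourier transform of $\chi_E$ vanishes on $\{\xi\in\C^2:\xi_1^2+\xi_2^2=k^2\}$ for some $k\ne0$. Dividing by $k^2-\xi_1^2-\xi_2^2$ and using the Paley--Wiener theorem, as in \cite{W1}, we get a compactly supported $w$ with
\[
\Delta w+k^2w=\chi_E.
\]
The complement of $E$ is connected, so $w=0$ there by analyticity.

Since $w\in W^{2,p}$ for all finite $p$, we have $\Delta w=0$ a.e. on $\{w=0\}$. Hence $E=\{w\ne0\}$ up to a null set. Testing the equation with $\Delta\bar w$ gives $\int|\Delta w|^2=k^2\int|\nabla w|^2$, because $\int_E\Delta\bar w=0$. So $k^2>0$, and $w$ is real by uniqueness of the compactly supported solution.

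We have shown that $\Delta w=(1-k^2w)\chi_{\{w\ne0\}}$. Solutions of $\Delta w=f\chi_{\{w\ne0\}}$ with $f$ H\"older continuous are locally $C^{1,1}$ \cite{ALS}. Thus $w$ solves \eqref{e:main} with $F=\operatorname{tr}M+k^2s-1$, and $E=\Omega$ up to a null set. Theorem~\ref{t:main} concludes the proof.\qed

\appendix
\section{Solutions with a prescribed analytic free boundary}

The local construction of a solution with a given analytic free boundary is carried out in \cite[Appendix A]{FSV1} for the Bernoulli problem. We need a version in which no radius is lost. We obtain it by Lewy's method of complex characteristics \cite{L1}.

\begin{proposition}\label{p:ext}
Assume \eqref{e:norm}. There are $\rho_0,C>0$, the same for all $F_r$ with $r\le1$, with the following property. Let $\rho\le\rho_0$, and let $\phi$ be holomorphic in $B_\rho$ and real on the axis, with $\phi(0)=\phi'(0)=0$ and $\|\phi\|_\rho\le1$. Then there is an analytic diffeomorphism $T_\phi$ of $B_\rho$ onto its image, with $T_\phi(\xi)=(\xi,\phi(\xi))$ and $DT_\phi(0)=I$, such that $W_\phi$ extends as an analytic solution to $T_\phi(B_\rho)$. The map
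\[
X_\phi:=(x,W_\phi,\nabla W_\phi,D^2W_\phi)\circ T_\phi
\]
has the following properties.
\begin{enumerate}[\rm(i)]
\item $DT_\phi\,DT_\phi^{\mathsf T}$ is a positive multiple of $F_M(X_\phi)$.
\item As a function of $(z,\bar z)$, it extends holomorphically to $B_\rho\times B_\rho$, with derivatives up to order six bounded by $C$.
\item $\|X_\phi-X_{\hat\phi}\|_{C^1(B_\rho\times B_\rho)}\le C\|\phi-\hat\phi\|_\rho$ for any two such functions.
\end{enumerate}
\end{proposition}

\begin{proof}
Near the origin, $W=W_\phi$ exists by the Cauchy--Kovalevskaya theorem. The same theorem solves the Beltrami equation associated with $a:=F_M(x,W,\nabla W,D^2W)$, with datum $z=x_1$ on the graph of $\phi$. The inverse map $T$ satisfies (i) near $0$. We derive a system for $X=X_\phi$ which extends it to the whole bidisc.

Let $\mathsf X:=(x,W,\nabla W,D^2W)$. For each component $f$ of $\mathsf X$, the expression $a^{il}f_{il}$ is a polynomial in $D\mathsf X$ with coefficients analytic in $\mathsf X$. This is clear for $x$, $W$ and $\nabla W$. For $D^2W$ it follows by differentiating the equation twice. The same is then true of the Laplace--Beltrami operator of the metric $a^{-1}$, applied to $f$. Since $z$ is isothermal and $D\mathsf X=DX\,(DT)^{-1}$, we obtain, writing $\zeta$ for $\bar z$,
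\[
X_{z\zeta}=\mathcal G(X,X_z,X_\zeta).
\]
The function $\mathcal G$ does not depend on $\phi$. It is holomorphic for $X$ near $(0,0,0,e_2\otimes e_2)$ and $DT$ near $I$, and polynomial in the other derivatives of $X$. Its bounds are uniform in $r\le1$.

On the diagonal $z=\zeta=\xi$, the Hessian of $W$ is the multiple of $(-\phi',1)\otimes(-\phi',1)$ determined by $F=0$. The vector $T_\eta$ is determined by (i). The third derivatives of $W$ are determined by the tangential derivative of the Hessian and by the differentiated equation. So the diagonal values of $Y:=(X,X_z,X_\zeta)$ are fixed analytic functions of $(\xi,\phi,\phi',\phi'')$, affine in $\phi''$. They are holomorphic in all of $B_\rho$, with bounded derivatives up to order five. The diagonal values of $X$ and $DT$ are within $C\rho$ of their values at $0$.

Regard the three components of $Y$ as independent unknowns in the system
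\begin{align*}
X(z,\zeta)&=X(\zeta,\zeta)+\int_\zeta^zX_z(t,\zeta)\,dt,\\
X_z(z,\zeta)&=X_z(z,z)+\int_z^\zeta\mathcal G(Y(z,t))\,dt,\\
X_\zeta(z,\zeta)&=X_\zeta(\zeta,\zeta)+\int_\zeta^z\mathcal G(Y(t,\zeta))\,dt .
\end{align*}
The segments of integration lie in $B_\rho$ and have length at most $2\rho_0$. For small $\rho_0$, the right side is a contraction on a fixed small ball, centered at the data, of bounded holomorphic maps on $B_\rho\times B_\rho$. The fixed point is a Lipschitz function of the data.

By uniqueness, the fixed point agrees near $0$ with the local solution. All identities valid near $0$ therefore persist by analytic continuation. In particular, the last two unknowns are the derivatives of the first, $X$ is real when $\zeta=\bar z$, and (i) holds. Writing $X=(T,s,p,M)$, we also have $ds=p\cdot dT$, $dp=M\,dT$ and $F(X)=0$. Since $DT$ is close to $I$, the map $T$ is a diffeomorphism, and $s\circ T^{-1}$ is the desired extension of $W$. The Lipschitz dependence on the data gives (iii).

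Finally, differentiate the integral system $l\le5$ times. Derivatives of $Y$ of order $l$ appear on the right side only in the data and, linearly, under the integrals. The latter terms are absorbed, on each smaller bidisc, when $\rho_0$ is small. Induction on $l$ gives (ii).
\end{proof}

\end{document}
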